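# Finitely many point sources determine the wave speed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global uniqueness for the nonlinear inverse problem of seismic imaging with finitely many shots. A smooth wave speed is determined by the waves of finitely many point sources, recorded on an arbitrary open set, provided that their first arrivals surround each point of the unknown region. This hypothesis is imposed on only one of the two speeds being compared. No smallness, convexity, analyticity or nontrapping condition is assumed, and the source waves may have caustics. A stronger form of the hypothesis determines an anisotropic metric and a density up to a diffeomorphism.

## 1. Introduction

Let $n\ge2$, and let $u_y$ be the wave generated by a shot at $y\in\mathbb R^n$:
$$
(c(x)^{-2}\partial_t^2-\Delta)u_y=\delta(t)\delta(x-y),\qquad u_y=0\ \text{ for }t<0. \tag{1}
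$$
Op 't Root, Stolk and de Hoop [OSH] proved that reverse time migration gives a partial microlocal inverse of the linearization of $c\mapsto u_y$, provided the source wave has no multipathing. They close with the problem of combining a discrete set of sources. The question behind this is whether finitely many shots determine $c$ itself.

### Previous results

- With a continuum of sources, uniqueness follows from the boundary control method [BeK]. Point sources filling an open set are treated in [ISTU]. Infinitely many point sources can also be encoded in one specially designed source [HLO].
- The Bukhgeim–Klibanov method [BuK, SU] needs only one measurement. It requires initial data that excite the whole unknown region, which excludes (1).
- For one impulsive wave, Romanov [R] and Ma, Potenciano-Machado and Salo [MPS] treat speeds close to a constant. Oksanen, Rakesh and Salo [ORS1] distinguish the Euclidean medium from any other by finitely many plane waves.
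- The strongest general result I know is [ORS2]. It uses finitely many plane waves together with auxiliary "complementary solutions", and assumes that one medium has no caustics and satisfies pseudoconvexity and spanning conditions. The Lorentzian result [ORS3] assumes that one metric is simple in each incident direction.
- Rakesh and Salo [RS] determine a potential, at constant speed, from two opposite plane waves.
- For one point source, uniqueness is known for a semidiscrete model [KLN] and for the linearization in an analytic setting [Bu]. Source caustics create artifacts even in the linearized problem [FG].

### Results

A *medium* is a complete connected smooth Riemannian $n$-manifold $(M,g)$ with a smooth positive density $\mu$. Put $A=\operatorname{div}_\mu\operatorname{grad}_g$. Let $u_y$ be the causal solution of $(\partial_t^2-A)u_y=\delta(t)\delta_y$, where $\delta_y$ is normalized by $\mu$.

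A *speed* is a smooth function $c>0$ on $\mathbb R^n$ for which $c^{-2}dx^2$ is complete. Equation (1) is the case $g=c^{-2}dx^2$, $\mu=c^{-2}dx$, $A=c^2\Delta$.

Let $T_y=d_g(\cdot,y)$. Call $y$ *regular at $p$* if $p\ne y$ and $p$ is not in the cut locus $\operatorname{Cut}(y)$. Then $\omega_y(p)=\operatorname{grad}T_y(p)$ is the direction of the first arrival at $p$. Nothing is assumed about later arrivals. We identify vectors and covectors using $g$.

**Definition.** A finite set $S\subset M$ *$k$-surrounds* $p$ if the following holds. For every nonzero $\nu\in T_pM$ and every nonzero homogeneous polynomial $Q$ of degree $k$ on $T_pM$, some $y\in S$ is regular at $p$ and satisfies
$$
\langle\omega_y(p),\nu\rangle>0,\qquad Q(\omega_y(p))\ne0 .
$$

For $k=0$ this says that every open half-space contains an arrival direction. For $k=1$ it says that every open half-space contains a basis of arrival directions. The condition becomes stronger as $k$ increases. By compactness of the set of normalized pairs $(\nu,Q)$, it is open in $p$ and in $S$.

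**Theorem 1.** *Let $c,\tilde c$ be speeds, $S\subset\mathbb R^n$ a finite set and $U$ a nonempty open set. Suppose $u_y=\tilde u_y$ on $U\times\mathbb R$ for all $y\in S$. Arrival directions refer to $c$ only.*

*(a) Let $D$ be a connected open set that meets $U$. Suppose each point of $D$ either is $1$-surrounded by $S$ or has a neighbourhood on which $c=\tilde c$. Then $c=\tilde c$ in $D$.*

*(b) Suppose $c=\tilde c$ outside a closed ball $K$, $U\not\subset K$, and $S$ $0$-surrounds each point of $K$. Suppose also that some constant vector is orthogonal to none of the arrival directions in $K$. Then $c=\tilde c$.*

Part (b) can hold with only $n+1$ sources, for instance at the vertices of a large simplex.

**Theorem 2.** *Let $(g,\mu)$ and $(\tilde g,\tilde\mu)$ be media on $\mathbb R^n$ that agree outside a closed ball $K$. Let $S$ be a finite set that $3$-surrounds each point of $K$ for $g$. Let $U\subset\mathbb R^n\setminus K$ be nonempty and open. Suppose that for each $y\in S$ there is a point $\tilde y$ with $u_y=\tilde u_{\tilde y}$ on $U\times\mathbb R$.*

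*Then there is a diffeomorphism $F$ of $\mathbb R^n$, equal to the identity outside $K$, with $F^*\tilde g=g$, $F^*\tilde\mu=\mu$ and $F(y)=\tilde y$ for $y\in S$.*

If both metrics are conformally Euclidean, then $F$ is conformal and hence is the identity. So speed and density are determined simultaneously.

**Proposition 3.** *In any medium, let $K$ be compact and let $\Sigma$ be an open set or a hypersurface. Suppose each point of $K$ is interior to a minimizing geodesic segment with both ends on $\Sigma$, transversally in the hypersurface case. Then some finite $S\subset\Sigma$ $3$-surrounds every point of $K$.*

Thus finitely many shots determine a speed in $K$, among all smooth speeds that agree with it outside $K$, in each of the following cases.

1. The speed is **arbitrary**, and the sources may lie anywhere in a neighbourhood of $K$.
2. The metric is simple on a ball containing $K$ in its interior and Euclidean outside that ball, and the sources lie on the boundary sphere.
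3. The sources lie on the surface $x_n=0$, and $K$ is covered by first-arrival diving rays. This holds for every compact $K\subset\{x_n>0\}$ in the linear gradient medium of the first example in [OSH], continued to $x_n<0$ by speeds at most the surface speed.

The number of shots can also be bounded independently of the complexity of the caustics.

**Corollary 4.** *Let $K$ be the closed unit ball. There are $\varepsilon>0$ and open balls $\Sigma_1,\dots,\Sigma_{3n-1}$ outside $K$, depending only on $n$, with the following property. Let $c=1$ outside $K$ and $|\nabla\log c|\le\varepsilon$. For all $y_i\in\Sigma_i$ and almost all $y_i'\in\Sigma_i$, these $6n-2$ shots, recorded on any nonempty open set, determine $c$ among all speeds equal to $1$ outside $K$.*

No bound on second derivatives is imposed here, so the rays may focus many times.

These are uniqueness theorems, and they use recordings for all times. I do not prove a stability estimate. The problem with a single source, or with illumination that does not surround, remains open.

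### Method

We continue the equality of the two media across an arbitrary hypersurface. An oscillation in their difference reflects each first arrival. If the arrivals surround the point, one of them is reflected into the region where the waves are already known to agree. Three devices turn this into a proof.

- The linearized scattered wave is supported in a space-time wedge, where pseudoconvex weights exist without any convexity in space.
- The Carleman estimate for such a weight misses a set of frequencies of codimension two. A blow-up argument treats that set.
- The nonlinear terms lose derivatives, but they are negligible along a suitable sequence of Carleman parameters.

Comparing two waves after aligning their fronts goes back to Romanov [R]. Using the boundary term of a Carleman estimate on a wave front is due to Rakesh and Salo [RS]. The combination (8) below is in the spirit of Alinhac's "good unknown". Our choice of coordinates imitates harmonic coordinates, and treating low time frequencies by an elliptic estimate is familiar from the work of Robbiano and Tataru.

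## 2. First arrivals

A hat denotes the Laplace transform in time. A *profile* at $p$ is a real distribution $r(x,s)$ on $V\times\mathbb R$, for some neighbourhood $V$ of $p$, with these properties:

- for some $\delta>0$, its restriction to $s<\delta$ is the extension by zero of a function in $C^\infty(V\times[0,\delta))$;
- for each $k$ we can write $r=\partial_s^lr_k$, where $r_k\in C^k$ and its derivatives of order at most $k$ are $O(e^s)$ for $s\ge0$.

We write $r(\cdot,0)$ for the limit from $s>0$. Profiles are preserved by sums, by multiplication with smooth functions of $x$, by $\partial_x$, and by $r\mapsto\partial_sr-r(\cdot,0)\delta(s)$.

Split a profile by a cutoff in $s$ that equals one for $s\le\delta/2$ and is supported in $s<\delta$. The late part contributes $O(|z|^le^{-\delta\operatorname{Re}z/2})$ to $\hat r$. Hence
$$
\|\hat r(\cdot,z)\|_{C^k}\le C_k/\operatorname{Re}z\qquad\text{if }\operatorname{Re}z\ge\max(2,|z|^{1/2}). \tag{2}
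$$

Suppose $|dT|_g=1$ and put $X=\operatorname{grad}T$. In the variables $x$ and $s=t-T(x)$, the operator $\partial_t^2-A$ becomes
$$
P=-A+[A,T]\partial_s,\qquad [A,T]=2X+(AT).
$$
It contains no $\partial_s^2$. For a profile $r$ we define the profile $P^+r$ by
$$
Pr=\big([A,T]\,r(\cdot,0)\big)\delta(s)+P^+r. \tag{3}
$$

Let $\chi_+^a(t)=t_+^a/\Gamma(a+1)$, continued analytically in $a$.

**Lemma 5.** *Let $u=u_y$ and $T=T_y$.*

*(i) We have $u=0$ for $t<T(x)$. If $\gamma$ is a unit speed geodesic from $y$ and $t>0$, then $dt-\dot\gamma(t)$ belongs to $WF(u)$ over $(\gamma(t),t)$. Hence $u|_{O\times\mathbb R}$ determines $T|_O$ for every open set $O$.*

*(ii) Let $y$ be regular at $p$. Near $(p,T(p))$, the set $WF(u)$ is conormal to $\{t=T(x)\}$. The distribution*
$$
b(x,s)=(\chi_+^{(n+1)/2}*_tu)(x,s+T(x))
$$
*is a profile at $p$. It satisfies $Pb=0$, and $b=\frac12\beta(x)s^2+O(s^3)$ as $s\downarrow0$, with $\beta>0$. As $\kappa\to+\infty$,*
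$$
\hat u(x,\kappa)=\kappa^{(n-3)/2}e^{-\kappa T(x)}\big(\beta(x)+O(1/\kappa)\big), \tag{4}
$$
*where the remainder is estimated in every $C^k$ norm near $p$.*

*Proof.* Part (i) is finite speed of propagation and propagation of singularities.

For (ii), Hadamard's construction [H, §17.4] applies on $M\setminus\operatorname{Cut}(y)$, which is star-shaped in normal coordinates. It gives parametrices supported in $t\ge T$, of the form
$$
\sum_{k\le l}a_k(x)\chi_+^{k-(n-1)/2}(t^2-T^2),\qquad a_0>0,
$$
whose errors are as smooth as we please for large $l$.

Multiply them by a cutoff $\chi\in C_c^\infty(M\setminus\operatorname{Cut}(y))$ equal to one near the minimizing segment from $y$ to $p$. This segment is unique, so $T(x)+d(x,p)-T(p)$ has a positive lower bound on $\operatorname{supp}d\chi$. By finite speed of propagation, the cutoff error does not affect a fixed neighbourhood of $(p,T(p))$. In that neighbourhood we therefore have
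$$
u\sim\sum_{k\ge0}\beta_k(x)\chi_+^{k-(n-1)/2}(t-T),\qquad \beta=\beta_0>0,
$$
with increasingly smooth remainders supported in $t\ge T$. This gives the assertions about $WF(u)$ and about $b$ for small $s$.

Next, $\hat u=(z^2-A)^{-1}\delta_y$, and $\delta_y\in(1-A)^lL^2$ for some $l$. For $\operatorname{Re}z\ge1$ the resolvent has norm at most one on this space. By elliptic regularity, every $C^k$ norm of $\hat u(\cdot,z)$ near $p$ is polynomially bounded in that half-plane. Laplace inversion on $\operatorname{Re}z=1$ gives the second property of a profile. The splitting used for (2) now gives (4). ∎

Consider two media, with corresponding sources $y\in S$ and $\tilde y$. A *matching* is a local isometry $F$ from an open subset of $M$ to $\tilde M$ such that $F^*\tilde\mu=\mu$ and $F^*\tilde u_{\tilde y}=u_y$ for all $y\in S$ and all times.

**Lemma 6.** *A density-preserving local isometry on a connected open set is a matching if its restriction to some nonempty open subset is a matching.*

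*Proof.* The Laplace transform of $u_y-F^*\tilde u_{\tilde y}$ is locally integrable. It is annihilated by $A-z^2$ off a discrete set, whose complement is connected. Elliptic unique continuation shows that it vanishes. ∎

We shall work in the following *local situation*. A neighbourhood of $p\in M$ is identified by a diffeomorphism with an open subset of $\tilde M$. The identification is a matching on $O=\{\varrho>0\}$, where $\varrho$ is smooth, $\varrho(p)=0$, and $\theta=d\varrho(p)$ has unit length.

The next lemma is the reason that no hypothesis is needed on the second medium.

**Lemma 7.** *In the local situation, if $y$ is regular at $p$ for $g$, then $\tilde y$ is regular at $p$ for $\tilde g$.*

*Proof.* By Lemma 5(i), $\tilde T=T$ on $O$. Thus $\tilde T(p)=T(p)>0$. Also $g=\tilde g$ at $p$.

Let $\xi$ be the final direction of a minimizing $\tilde g$-geodesic from $\tilde y$ to $p$. Choose $q$ on this geodesic close to $p$. The function $\tilde d(\tilde y,q)+\tilde d(q,\cdot)$ is smooth near $p$ and has differential $\xi$ there. It dominates $T$ on $O$, with equality at $p$. Hence $\xi-dT(p)=\alpha\theta$ with $\alpha\ge0$.

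Suppose $\alpha>0$. Since $\xi$ and $dT(p)$ have unit length, $\langle\xi,\theta\rangle=\alpha/2>0$. So the geodesic continues into $O$, where it carries singularities of $\tilde u=u$. Since $WF(u)$ is closed, it contains $dt-\xi$ over $(p,T(p))$. This contradicts Lemma 5(ii). Thus $\xi=dT(p)$, and the minimizing geodesic is unique.

For $x$ near $p$, apply the $\tilde g$-geodesic flow for time $-1$ to the vector $T(x)\operatorname{grad}_gT(x)$. Call the result $\mathbf v(x)$. This is a smooth map into $T\tilde M$. For $x\in O$ we have $\mathbf v(x)\in T_{\tilde y}\tilde M$ and $\widetilde\exp\,\mathbf v(x)=x$. By continuity, $d\mathbf v(p)$ is tangent to that fibre and is a right inverse of the differential of $\widetilde\exp_{\tilde y}$. So $p$ is not conjugate to $\tilde y$ along the unique minimizer. ∎

## 3. Reduction to a unique continuation theorem

We work near $0\in\mathbb R^n$ with an operator $A$ as above and $g^{ik}(0)=\delta^{ik}$. Let $\varrho(0)=0$, and let $\theta=d\varrho(0)$ have unit length. Let $T_j$ be finitely many smooth solutions of $|dT_j|_g=1$, with associated $X_j$, $P_j$ and $\omega_j=X_j(0)$.

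Let $\psi$ be a smooth $\mathbb R^m$-valued function vanishing on $\{\varrho>0\}$. Define $\mathcal M(\psi)$ to be the smallest $C^\infty$-module of germs at $0$ such that:

- it contains the components of $\psi$ and is closed under differentiation;
- it contains each smooth $\vartheta$ that vanishes on $\{\varrho>0\}$ and satisfies $Y\vartheta\in\mathcal M(\psi)$ for some real vector field $Y$ with $Y\varrho(0)\ne0$.

**Theorem 8.** *Suppose there are profiles $v_j$ vanishing for $\varrho(x)>0$, and smooth $\mathbb R^m$-valued functions $R_j$, with the following properties.*

*(H1) $v_j(\cdot,0)=R_j\cdot\psi$.*

*(H2) $P_j^+v_j$ is a finite sum of terms $q(x)r(x,s)$. Here $r$ is a profile, and $q$ is either a derivative of order at most one of a component of $\psi$, or a product of two elements of $\mathcal M(\psi)$.*

*(H3) $\omega_j\cdot\theta\ne0$ for all $j$. For each $\nu\ne0$, the vectors $R_j(0)$ with $\omega_j\cdot\nu>0$ span $\mathbb R^m$.*

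*Then $\psi=0$ near $0$.*

We prove this in Section 4. First we deduce the local step for the inverse problem.

**Proposition 9.** *In the local situation, let $J$ be the set of $y\in S$ that are regular at $p$ and satisfy $\langle\omega_y(p),\theta\rangle\ne0$.*

*(a) Suppose the media are speeds and the identification is the identity. If every open half-space contains some $\omega_y(p)$ with $y\in J$, then $c=\tilde c$ near $p$.*

*(b) If $S$ $3$-surrounds $p$, there is a matching near $p$ that agrees with the given identification on $O$.*

*Proof.* By Lemma 7, the sources in $J$ are regular for both media. For a symmetric matrix $h$, write $h(\partial,\partial)=\sum h^{ik}\partial_i\partial_k$.

*Step 1: coordinates.* We arrange that
$$
H:=A-\tilde A=h(\partial,\partial),\qquad h=\sum_{l=1}^mf_l(x)h_l, \tag{5}
$$
with constant symmetric matrices $h_l$. In case (a) this holds with $m=1$ and $h_1=I$.

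In case (b), choose $y_1,\dots,y_n\in J$ with independent arrival directions. By (4), the functions $x^i=\hat u_{y_i}(\cdot,\kappa)$ are coordinates near $p$ for a large fixed $\kappa$. The corresponding functions $\tilde x^i$ agree with them on $O$, so they are coordinates too. Replace the identification by $\tilde x^{-1}\circ x$, which does not change it on $O$ near $p$.

The first-order coefficients of $A$ are now $Ax^i=\kappa^2x^i$, and the same holds for $\tilde A$. This gives (5), with the $h_l$ a basis of the symmetric matrices.

In both cases an affine change of coordinates gives $p=0$ and $g^{ik}(0)=\delta^{ik}$. For every $\nu\ne0$,
$$
\big\{(h_l(\omega_y,\omega_y))_{l=1}^m:\ y\in J,\ \omega_y\cdot\nu>0\big\}\ \text{ spans }\mathbb R^m. \tag{6}
$$
In case (a) this is the hypothesis. In case (b), apply the definition of surrounding to $\theta\cdot\omega$ times an arbitrary nonzero quadratic form.

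*Step 2: the function $\psi$.* By (6), we can choose $m$ sources in $J$ for which the vectors in (6) are independent. Fix a large $\kappa'$. Let $\psi^0$ be the vector of the differences $\hat{\tilde u}_{\tilde y}(\cdot,\kappa')-\hat u_y(\cdot,\kappa')$ for these sources. It vanishes on $O$, and
$$
(A-\kappa'^2)\psi^0_y=\sum_lf_l\;h_l(\partial,\partial)\hat{\tilde u}_{\tilde y}(\cdot,\kappa').
$$
By (4), the matrix multiplying $f$ is invertible near $0$. Let $C(x)$ be its inverse and put $\psi=C\psi^0$. Then
$$
f=A\psi+\mathcal D\psi, \tag{7}
$$
where $\mathcal D$ is a first-order matrix differential operator. In particular $f_l\in\mathcal M(\psi)$.

*Step 3: the profiles.* Fix a source in $J$ and put $\vartheta=T-\tilde T$, which vanishes on $O$. The two eikonal equations give
$$
\langle dT+d\tilde T,d\vartheta\rangle_g=-h(d\tilde T,d\tilde T),
\qquad\text{that is,}\qquad
2X\vartheta=-h(d\tilde T,d\tilde T)+|d\vartheta|_g^2 .
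$$
The vector field in the first equation equals $2\omega$ at $0$, so it is transversal to $\{\varrho=0\}$. Hence $\vartheta\in\mathcal M(\psi)$.

Let $b,\tilde b$ be the profiles of Lemma 5, so that $Pb=\tilde P\tilde b=0$. Put
$$
w=\tilde b+\vartheta\,\partial_s\tilde b-b,\qquad
r_l=h_l(\partial-d\tilde T\,\partial_s,\ \partial-d\tilde T\,\partial_s)\tilde b. \tag{8}
$$
These are profiles, because $\tilde b=O(s^2)$. They satisfy $w(\cdot,0)=0$ and $r_l(\cdot,0)=\tilde\beta\,h_l(d\tilde T,d\tilde T)$. We have
$$
P-\tilde P=-H+[H,\tilde T]\partial_s+[A,\vartheta]\partial_s,\qquad
[P,\vartheta]=-[A,\vartheta]+2(X\vartheta)\partial_s .
$$
Therefore
$$
\begin{aligned}
Pw&=(P-\tilde P)\tilde b+[P,\vartheta]\partial_s\tilde b+\vartheta(P-\tilde P)\partial_s\tilde b\\
&=-\sum_lf_lr_l+|d\vartheta|_g^2\,\partial_s^2\tilde b+\vartheta(P-\tilde P)\partial_s\tilde b .
\end{aligned}
$$
The last two terms are of the quadratic type allowed in (H2).

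Set $v=\sum_l\psi_lr_l-w$. It vanishes over $O$. Modulo terms allowed in (H2), $P^+v$ equals $\sum_l(f_l-A\psi_l)r_l$, which is itself allowed by (7). So (H2) holds. Condition (H1) holds with $R=(r_l(\cdot,0))_l$, and (H3) follows from (6).

Theorem 8 gives $\psi=0$ near $0$. By (7), $f=0$, so $A=\tilde A$ near $0$. Thus $g=\tilde g$ and $\mu/\tilde\mu$ is constant there. The constant is one, because it is one on $O$. Lemma 6 completes the proof. ∎

## 4. Proof of Theorem 8

Unmarked norms are $L^2$ norms, and $\|W\|_{1,\tau}^2=\|\nabla W\|^2+\tau^2\|W\|^2$. For functions of $(x,s)$, norms are taken over $s>0$ and the gradient includes $\partial_s$. We omit the index $j$ when only one wave is involved.

### 4.1. Two Carleman estimates

For a large constant $\Lambda$, put
$$
\phi_0=\varrho-|x|^2,\qquad \phi=(e^{\Lambda\phi_0}-1)/\Lambda .
$$
On $\{\varrho\le0\}$ we have $\phi\le0$, with equality only at $0$. Define
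$$
\zeta=i\xi-d\phi(x),\qquad a=\sum g^{ik}\zeta_i\zeta_k,\qquad
\lambda=X\cdot\zeta,\qquad \nu=\operatorname{Re}(\bar a\zeta).
$$
Of these, only $\lambda$ depends on $j$. At $x=0$ we have $a=1-|\xi|^2-2i\theta\cdot\xi$, and a direct calculation gives
$$
\nu(0,\xi)=(|\xi|^2-1)\theta-2(\theta\cdot\xi)\xi,\qquad |\nu(0,\xi)|=|a(0,\xi)|. \tag{9}
$$

**Lemma 10.** *For large $\Lambda$ there are a neighbourhood $V$ of $0$ and constants $\varepsilon_0\in(0,\frac12)$ and $c_0,C>0$ such that the following hold for large $\tau$.*

*(i) Let $0\le\gamma\le\varepsilon_0$, $\Phi=\phi(x)-\gamma s+\Lambda s^2/2$ and $P_\Phi=e^{\tau\Phi}Pe^{-\tau\Phi}$. For real $W\in C_c^\infty(V\times[0,\varepsilon_0))$,*
$$
\mathcal B(W|_{s=0})+c_0\|W\|_{1,\tau}^2\le C\tau^{-1}\|P_\Phi W\|^2. \tag{10}
$$
*Here, for a smooth function $k$ independent of $\tau$,*
$$
\begin{aligned}
\mathcal B(G)=\int\Big[&\tfrac12(X\phi)\big(|dG|_g^2-\tau^2|d\phi|_g^2G^2\big)-(XG)\langle d\phi,dG\rangle_g\\
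&-\gamma\big((XG)^2+\tau^2(X\phi)^2G^2\big)-kG\,XG\Big]\,dv_g .
\end{aligned}
$$

*(ii) Let $p_\sigma=-a+2\sigma\lambda$, where $\sigma\in\mathbb C$ and $|\sigma|\le2\varepsilon_0$. Then $\{\operatorname{Re}p_\sigma,\operatorname{Im}p_\sigma\}\ge1$ at the zeros of $p_\sigma$ over $\overline V$. For $|z|\le2\varepsilon_0\tau$ and $W\in C_c^\infty(V)$,*
$$
\tau^{3/2}\|W\|\le C\|P_{z,\tau}W\|,\qquad
P_{z,\tau}=e^{\tau\phi}(-A+z[A,T])e^{-\tau\phi}. \tag{11}
$$

*Proof.* (i) In this part, gradients, Hessians, inner products and $\Box=\operatorname{div}\operatorname{grad}$ refer to the Lorentzian metric $\mathbf g=g-dt^2$. Put $Z=\nabla\Phi$. At the origin, for $\gamma=0$,
$$
\Phi''=\phi_0''+\Lambda(d\phi^2+ds^2).
$$

On the null hyperplane $\ker ds$, the form $\mathbf g$ is nonnegative, and its kernel is the direction of the incident ray. Since $\omega\cdot\theta\ne0$, it is positive definite on $\ker ds\cap\ker d\phi$. Choose a constant $\alpha$ such that $\phi_0''+\alpha\mathbf g$ is positive definite on this subspace. For large $\Lambda$ we then have
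$$
\Phi''+\alpha\mathbf g>0,\qquad(\Phi''-\alpha\mathbf g)(Z,Z)>0. \tag{12}
$$
These inequalities persist near the origin and for small $\gamma$.

Put $k=\frac12\Box\Phi+\alpha$ and
$$
L_1W=\Box W+\tau^2\langle Z,Z\rangle W,\qquad L_2W=-2\tau(ZW+kW).
$$
Then $\|P_\Phi W+L_1W+L_2W\|\le C\|W\|_{1,\tau}$. The product rule gives
$$
\frac{L_1W\,L_2W}{2\tau}=-\operatorname{div}\mathcal J+(\Phi''+\alpha\mathbf g)(\nabla W,\nabla W)+\tau^2(\Phi''-\alpha\mathbf g)(Z,Z)W^2+W\langle\nabla k,\nabla W\rangle,
$$
where
$$
\mathcal J=(ZW+kW)\nabla W-\tfrac12\big(\langle\nabla W,\nabla W\rangle-\tau^2\langle Z,Z\rangle W^2\big)Z .
$$

Integrate over $s>0$. The divergence term gives $\int_{s=0}ds(\mathcal J)\,dv_g$. At $s=0$, writing $G=W|_{s=0}$, we have
$$
\begin{gathered}
ds(\nabla W)=-XG,\qquad ds(Z)=-X\phi,\qquad \langle Z,Z\rangle=|d\phi|_g^2+2\gamma X\phi,\\
ZW=\langle d\phi,dG\rangle_g+\gamma XG-W_sX\phi,\qquad
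\langle\nabla W,\nabla W\rangle=|dG|_g^2-2W_sXG .
\end{gathered}
$$
The terms containing $W_s$ cancel, and the boundary integral equals $\mathcal B(G)$. Now use (12) and $2L_1W\,L_2W\le(L_1W+L_2W)^2$, and absorb the lower-order terms for large $\tau$.

(ii) For $x=0$ and $\sigma=0$, the zeros are given by $|\xi|=1$, $\xi\perp\theta$. There the bracket equals
$$
4\phi''(\xi,\xi)+4\phi''(\theta,\theta)=4\Lambda+O(1).
$$
The zeros stay in a compact set, so the lower bound persists for small $x$ and $\sigma$.

The estimate is now Hörmander's elliptic Carleman estimate. Indeed, $\tau^{-2}P_{z,\tau}$ has semiclassical principal symbol $p=p_{z/\tau}$. For a large constant $C_1$,
$$
C_1|p|^2+\{\operatorname{Re}p,\operatorname{Im}p\}\ge C_1^{-1}\langle\xi\rangle^4 .
$$
Split the operator into its symmetric and antisymmetric parts and apply Gårding's inequality. ∎

Fix $\Lambda$, $V$ and $\varepsilon_0$ that work for all $j$. Shrink $V$ so that all the data are defined near $\overline V$ and $X_j\phi\ne0$ on $\overline V$. Then $\lambda_j$ does not vanish over $\overline V$. When necessary, coefficients are extended from a neighbourhood of $\overline V$ to $\mathbb R^n$ with all derivatives bounded.

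### 4.2. Making the nonlinear terms negligible

Suppose, for a contradiction, that $0\in\operatorname{supp}\psi$. Multiply $\psi$ and the $v_j$ by a cutoff in $C_c^\infty(V)$ equal to one near $0$, and keep the same notation. For $t>0$ put
$$
E(t)=\|\psi\|_{L^2(\{\phi>-t\})}.
$$
Then $E(t)>0$. Also $E(t)=O(t^k)$ for all $k$, since $\psi$ vanishes on $\{\phi\ge0\}$.

Every $q\in\mathcal M(\psi)$ satisfies, for small $t$,
$$
\sup_{\phi\ge-t}|\partial^\alpha q|\le C_\alpha E(t)^{3/4}. \tag{13}
$$
This is a property of germs, because the sets $\{\varrho\le0,\ \phi\ge-t\}$ shrink to $\{0\}$. To prove it for $\psi$, take $\phi$ as a coordinate. On the half-space $\{\phi>-t\}$, use Sobolev embedding and
$$
\|\psi\|_{H^l}\le C\|\psi\|_{L^2}^{3/4}\|\psi\|_{H^{4l}}^{1/4},
$$
with constants independent of $t$. Module operations and differentiation preserve (13). So does the passage from $Y\vartheta$ to $\vartheta$: choose coordinates in which $Y/(Y\phi)=\partial_\phi$, and integrate from $\phi=0$.

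Call a measurable function $q$ on $V$ *negligible* if it vanishes on $\{\phi\ge0\}$ and satisfies $|q|\le CE(-\phi)^{3/2}$ elsewhere. Any bounded function that vanishes on $\{\varrho>0\}$ and near $0$ is negligible. This covers the errors introduced by the cutoff. By (13), the products in (H2) are negligible too.

Thus (H1) still holds, and
$$
P_j^+v_j=\sum q(x)r(x,s), \tag{14}
$$
where each $q$ is either negligible or a derivative of order at most one of a component of $\psi$. Put
$$
\Psi=e^{\tau\phi}\psi,\qquad G_j=R_j\cdot\Psi,\qquad N=\|\Psi\|_{1,\tau}.
$$

**Lemma 11.** *There is a sequence $\tau\to\infty$ along which, for every $\epsilon>0$ and every negligible $q$,*
$$
e^{-\epsilon\tau}+\|e^{\tau\phi}q\|=O(\tau^{-\infty})N. \tag{15}
$$

*Proof.* Define $L(\tau)$ by $e^{-L(\tau)}=\sup_{t>0}e^{-\tau t}E(t)$. Then $N\ge e^{-L(\tau)}$. Positivity of $E$ gives $\limsup L(\tau)/\tau\le0$, which proves the assertion about $e^{-\epsilon\tau}$. Flatness of $E$ gives $L(\tau)/\log\tau\to\infty$.

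A negligible $q$ satisfies $|e^{\tau\phi}q|\le Ce^{-\frac32L(2\tau/3)}$. It is therefore enough to show that
$$
\limsup_{\tau\to\infty}\frac{\frac32L(2\tau/3)-L(\tau)}{\log\tau}=\infty .
$$
If this fails, then for all large $\tau$,
$$
\frac{L(\tau)}{\tau}\le\frac{L(3\tau/2)}{3\tau/2}+C\frac{\log\tau}{\tau}.
$$
Iterating and using $\limsup L(\tau)/\tau\le0$ gives $L(\tau)\le C'\log\tau$. This contradicts flatness. ∎

From now on $\tau$ runs through this sequence. Outside any fixed neighbourhood of $0$, the function $\Psi$ and its gradient are exponentially small. Hence
$$
\|G_j-R_j(0)\cdot\Psi\|_{1,\tau}=o(N). \tag{16}
$$

### 4.3. Frequencies reflected into the known region

Let $\mathcal F$ be the unitary Fourier transform, with dual variable $\eta=\tau\xi$.

**Lemma 12.** *For each $j$ and each $\epsilon>0$,*
$$
\int_{\omega_j\cdot\nu(0,\xi)\ge\epsilon\langle\xi\rangle^2}(\tau^2+|\eta|^2)\,|\mathcal FG_j(\eta)|^2\,d\eta=o(N^2).
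$$

*Proof.* Fix $\gamma=\min(\varepsilon_0,\epsilon/8)$. Choose $\delta<\min(\varepsilon_0,\gamma/\Lambda)$ such that the profiles in question are smooth for $0\le s\le\delta$. Let $\chi_1(s)$ equal one near $0$ and be supported in $s<\delta$. Put $W=e^{\tau\Phi}\chi_1v$, whose trace at $s=0$ is $G$.

On the support of $W$ we have $\Phi\le\phi-\gamma s/2$ and $\phi\le0$. So the term of $P_\Phi W$ containing $\chi_1'$ is exponentially small. By (14) and (15), $\|P_\Phi W\|\le CN$. Since $|\mathcal B(G)|\le CN^2$, estimate (10) gives
$$
\|W\|_{1,\tau}\le CN .
$$

Choose a real smooth function $\chi_0$ that vanishes on $(-\infty,\epsilon/2]$ and equals one on $[\epsilon,\infty)$. Let $\Pi$ be the Fourier multiplier in $x$ with symbol $\chi_0(\omega\cdot\nu(0,\xi)/\langle\xi\rangle^2)$. This is a real, even symbol of order zero, so $\Pi$ preserves real functions.

For a smooth coefficient $e$, the semiclassical calculus shows that $\tau[\Pi,e]$, $[\Pi,e]\partial_x$ and $\partial_x[\Pi,e]$ are uniformly bounded on $L^2$. Every second-order term of $P_\Phi$ contains a factor $\tau$ or $\partial_x$, because there is no $\partial_s^2$. Take $\chi_2\in C_c^\infty(V)$ equal to one near $0$. It follows that
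$$
\|P_\Phi(\chi_2\Pi W)\|\le C\big(\|P_\Phi W\|+\|W\|_{1,\tau}\big)\le CN .
$$
A second application of (10) gives $\mathcal B(\chi_2\Pi G)\le CN^2/\tau$.

The same commutator bounds show that $\Pi G$ has norm $o(N)$ in $\|\cdot\|_{1,\tau}$ outside any fixed neighbourhood of $0$. So, with an error $o(N^2)$, we may remove $\chi_2$ and freeze the coefficients of $\mathcal B$ at $0$. The term containing $k$ is $O(N^2/\tau)$. By Plancherel's theorem and (9),
$$
\mathcal B(\chi_2\Pi G)=\tau^2\int\Big(\tfrac12\,\omega\cdot\nu(0,\xi)-\gamma|\lambda(0,\xi)|^2\Big)|\mathcal F\Pi G|^2\,d\eta+o(N^2).
$$
Since $|\lambda(0,\xi)|\le\langle\xi\rangle$, the main term is at least $\frac\epsilon8\|\Pi G\|_{1,\tau}^2$. Hence $\|\Pi G\|_{1,\tau}=o(N)$. ∎

### 4.4. Frequencies near $a=0$

Lemma 12 gives no information near the zeros of $a$. There we use wave packets.

For $\rho=(x,\xi)$ and a variable $y\in\mathbb R^n$, put
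$$
\mathcal U_\rho G(y)=e^{-i\sqrt\tau\,\xi\cdot y}\,G(x+y/\sqrt\tau),\qquad d\rho=(2\pi)^{-n}\tau^{n/2}\,dx\,d\xi .
$$
Let $e_\alpha$, $\alpha\in\mathbb N^n$, be the orthonormal Hermite functions, so that $e_0$ is the Gaussian. Plancherel's theorem gives
$$
\int|\langle\mathcal U_\rho G,e_\alpha\rangle|^2\,d\rho=\|G\|^2 .
$$
Define $\|F\|_*^2=\sum_\alpha(1+|\alpha|)^{-n-1}|\langle F,e_\alpha\rangle|^2$. Then $\int\|\mathcal U_\rho G\|_*^2\,d\rho=C\|G\|^2$. Sets bounded in $\|\cdot\|_*$ are bounded in the space $\mathcal S'$ of tempered distributions.

Put $\sigma_j=a/(2\lambda_j)$, and define the compact set
$$
\Theta_j=\{(x,\xi):\ x\in\overline V,\ |\sigma_j|\le\varepsilon_0,\ \operatorname{Re}\sigma_j\ge0\}.
$$

**Lemma 13.** *For each $j$,*
$$
\tau^2\int_{\Theta_j}|\langle\mathcal U_\rho G_j,e_0\rangle|^2\,d\rho=o(N^2).
$$

*Proof.* Suppose that the left side is at least a fixed positive multiple of $N^2$ along a subsequence.

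*Step 1: a nonzero limit.* The integral over $\Theta$ of $\|\mathcal U_\rho\Psi\|_*^2+\tau^{-n-2}N^2$ is $O(N^2/\tau^2)$. So there are points $\rho=\rho_\tau\in\Theta$ at which $d=|\langle\mathcal U_\rho G,e_0\rangle|$ satisfies
$$
\|\mathcal U_\rho\Psi\|_*^2+\tau^{-n-2}N^2\le Cd^2. \tag{17}
$$
The sequences $d^{-1}\mathcal U_\rho\Psi$ and $d^{-1}\mathcal U_\rho G$ are bounded in $\mathcal S'$. After passing to a subsequence, $\rho_\tau$ converges and $d^{-1}\mathcal U_\rho G\to G_\infty$ in $\mathcal S'$. We have $|\langle G_\infty,e_0\rangle|=1$, and $\lambda_\tau:=\lambda(\rho_\tau)\to\lambda_\infty\ne0$.

*Step 2: the rescaled equation.* Fix $\kappa\ge1$ and put
$$
z=\tau\sigma(\rho_\tau)+\kappa\sqrt\tau,\qquad W=e^{\tau\phi}\,\hat v(\cdot,z).
$$
For large $\tau$ we have $\operatorname{Re}z\ge\sqrt\tau$ and $|z|\le2\varepsilon_0\tau$, so (2) and (11) apply. By (3) and (14),
$$
P_{z,\tau}W=e^{\tau\phi}[A,T]e^{-\tau\phi}G+\sum e^{\tau\phi}q\,\hat r(\cdot,z). \tag{18}
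$$
In particular $\|W\|\le CN$. By (17), the function $W^\sharp=\sqrt\tau\,d^{-1}\mathcal U_\rho W$ has $L^2$ norm bounded by a fixed power of $\tau$.

Conjugation by $\mathcal U_\rho$ replaces $x$ and $D_x/\tau$ by $x_\tau+\tau^{-1/2}y$ and $\xi_\tau+\tau^{-1/2}D_y$. The symbol $p_{\sigma(\rho_\tau)}$ vanishes at $\rho_\tau$. Let $\ell_\tau(y,D_y)$ be its linearization there. Taylor's formula gives
$$
\tau^{-3/2}\,\mathcal U_\rho P_{z,\tau}\,\mathcal U_\rho^{-1}=\ell_\tau+2\kappa\lambda_\tau+\tau^{-1/2}Q_\tau .
$$
Here $Q_\tau$ is a second-order differential operator whose coefficients, with all their derivatives, are uniformly $O(\langle y\rangle^2)$. So the $Q_\tau$ preserve bounded sequences in $\mathcal S'$. Moreover $\ell_\tau\to\ell$, and $\{\operatorname{Re}\ell,\operatorname{Im}\ell\}\ge1$ by Lemma 10(ii).

Apply $(\tau d)^{-1}\mathcal U_\rho$ to (18). The first term on the right converges to $2\lambda_\infty G_\infty$. The terms linear in $\psi$ tend to zero in $\mathcal S'$, by (17) and because $\hat r=O(\tau^{-1/2})$ with all derivatives. The negligible terms tend to zero in $L^2$, by (15) and (17). Therefore
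$$
(\ell_\tau+2\kappa\lambda_\tau+\tau^{-1/2}Q_\tau)W^\sharp\longrightarrow2\lambda_\infty G_\infty\quad\text{in }\mathcal S'. \tag{19}
$$

*Step 3: $W^\sharp$ is bounded in $\mathcal S'$.* Since the bracket is positive, an affine symplectic map takes the symbol of $\ell_\tau+2\kappa\lambda_\tau$ to a positive multiple of that of $D_1+iy_1$. These maps can be chosen to converge. They are implemented by metaplectic operators and phase space translations [H, Theorem 18.5.9], which together with their inverses are equicontinuous on $\mathcal S$.

The operator $D_1+iy_1=-i(\partial_1-y_1)$ is a creation operator. Its action on Hermite expansions shows that it has a continuous left inverse on $\mathcal S'$. Thus the operators $\ell_\tau+2\kappa\lambda_\tau$ have left inverses that preserve bounded sequences.

Apply these inverses to (19). If $\tau^{-k}W^\sharp$ is bounded in $\mathcal S'$, then so is $\tau^{-\max(k-1/2,0)}W^\sharp$. Starting from the polynomial bound, finitely many steps show that $W^\sharp$ is bounded.

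*Step 4: contradiction.* Take a subsequential limit in (19). It shows that
$$
G_\infty\in(\ell+2\kappa\lambda_\infty)\mathcal S'\qquad\text{for every }\kappa\ge1 .
$$
Note that $G_\infty$ was fixed before $\kappa$ was chosen. After one metaplectic conjugation, independent of $\kappa$, we obtain a nonzero $G'\in\mathcal S'$ and a constant $\lambda'\ne0$ such that $G'$ is in the range of $\partial_1-y_1+\kappa\lambda'$ for every $\kappa\ge1$.

Write $y=(y_1,y')$. For $\varphi\in\mathcal S(\mathbb R^{n-1})$, the entire function
$$
w\longmapsto G'\big(e^{-y_1^2/2+wy_1}\varphi(y')\big)
$$
vanishes at $w=\kappa\lambda'$, because the test function is then annihilated by the transposed operator. So it vanishes identically. Differentiating at $w=0$ shows that $G'$ annihilates every Hermite function. Hence $G'=0$, a contradiction. ∎

### 4.5. Combining the waves

By (H3) and compactness of the sphere, there is $c_1>0$ such that
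$$
|\Xi|^2\le C\sum_{j:\ \omega_j\cdot\nu\ge c_1|\nu|}|R_j(0)\cdot\Xi|^2
\qquad(\Xi\in\mathbb C^m,\ \nu\in\mathbb R^n). \tag{20}
$$
Apply this with $\Xi=\mathcal F\Psi(\eta)$ and $\nu=\nu(0,\xi)$. By (9), (16) and Lemma 12, for each $\epsilon>0$,
$$
\int_{|a(0,\xi)|\ge\epsilon\langle\xi\rangle^2}(\tau^2+|\eta|^2)|\mathcal F\Psi|^2\,d\eta=o(N^2). \tag{21}
$$
For $\epsilon=\frac12$ the complementary set lies in $|\xi|^2<3$. Hence
$$
N^2\le4\tau^2\|\Psi\|^2+o(N^2). \tag{22}
$$

The measure $\tau^2|\langle\mathcal U_\rho\Psi,e_0\rangle|^2d\rho$ has total mass $\tau^2\|\Psi\|^2$. Its marginals in $x$ and $\xi$ are $\tau^2|\Psi|^2dx$ and $\tau^2|\mathcal F\Psi|^2d\eta$, each convolved with a Gaussian of width $\tau^{-1/2}$ in the respective variable. By (21) and the concentration of $\Psi$ at $0$, all but $o(N^2)$ of its mass lies in any given neighbourhood $\mathcal N$ of the compact set $\{x=0,\ a(0,\xi)=0\}$.

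Choose $\mathcal N$ so small that on it $x\in V$, $|\sigma_j|\le\varepsilon_0$ and $|X_j(x)-\omega_j|\le c_1$ for all $j$. We have
$$
\operatorname{Re}\sigma_j=\frac{X_j(x)\cdot\nu(x,\xi)}{2|\lambda_j|^2}.
$$
So a point $\rho\in\mathcal N$ belongs to $\Theta_j$ whenever $\omega_j\cdot\nu(\rho)\ge c_1|\nu(\rho)|$. Apply (20) with $\Xi=\langle\mathcal U_\rho\Psi,e_0\rangle$ and $\nu=\nu(\rho)$. By (16) and Lemma 13,
$$
\tau^2\|\Psi\|^2\le C\sum_j\tau^2\int_{\Theta_j}|\langle\mathcal U_\rho G_j,e_0\rangle|^2d\rho+o(N^2)=o(N^2).
$$
This contradicts (22), since $N>0$. Theorem 8 is proved. ∎

## 5. The global results

**Proof of Theorem 1.** Fix $y\in S$. On $U\setminus\{y\}$ we have
$$
c^{-2}\hat u_y(\cdot,1)=\Delta\hat u_y(\cdot,1)=\tilde c^{-2}\hat u_y(\cdot,1).
$$
The function $\hat u_y(\cdot,1)$ vanishes on no open set. So $c=\tilde c$ on $U$, and the identity is a matching there.

(a) Let $O\subset D$ be the largest open set on which the identity is a matching. It is nonempty. If $O\ne D$, then, since $D$ is connected, some open ball in $O$ has a boundary point $p\in D\setminus O$. Let $\theta$ be its inward normal at $p$.

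If $p$ is $1$-surrounded, the definition with $Q(\omega)=\langle\theta,\omega\rangle$ gives the hypothesis of Proposition 9(a). So under either alternative in the theorem, $c=\tilde c$ near $p$. Lemma 6 gives $p\in O$, a contradiction.

(b) Let $\theta$ be the constant vector in the hypothesis. If $c\ne\tilde c$, let $p\in K$ maximize $\theta\cdot x$ on $\operatorname{supp}(c-\tilde c)$. The union of the half-space $\{\theta\cdot x>\theta\cdot p\}$ and $\mathbb R^n\setminus K$ is connected and meets $U$. By Lemma 6, the identity is a matching on it. Proposition 9(a) gives $c=\tilde c$ near $p$, a contradiction. ∎

**Proof of Theorem 2.** By Lemma 6, the identity is a matching on $\mathbb R^n\setminus K$. By openness, $S$ $3$-surrounds every point of a slightly larger concentric open ball $\Omega$.

Let $F$ be a germ of a matching at $x_0\in\Omega$. As a local isometry it satisfies
$$
F=\widetilde\exp_{F(x_0)}\circ dF_{x_0}\circ\exp_{x_0}^{-1}. \tag{23}
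$$
By completeness of $\tilde g$, this formula defines a smooth map on the geodesic ball $B(x_0,r_0)$. Here $r_0$ is the smaller of the injectivity radius at $x_0$ and the distance from $x_0$ to $\partial\Omega$.

Suppose this map is a matching on $B(x_0,r)$ with $r<r_0$. At each boundary point its differential is an isometry, so we are in the local situation. Proposition 9(b) extends the matching across that point. The extension takes radial geodesics to geodesics, so it is again given by (23). By compactness of the sphere, (23) is a matching on a larger ball. It is therefore a matching on all of $B(x_0,r_0)$.

The radii $r_0$ are locally bounded below. So germs of matchings continue along every path in $\Omega$, and they do so uniquely, because a local isometry on a connected set is determined by a germ. Since $\Omega$ is simply connected, the identity germ at a point of $\Omega\setminus K$ extends to a matching on $\Omega$. It equals the identity on the connected set $\Omega\setminus K$.

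We obtain a matching $F:\mathbb R^n\to\mathbb R^n$. A local isometry from a complete manifold to a connected one is a covering, so $F$ is a diffeomorphism. Finally, $\hat u_y(\cdot,1)$ is singular exactly at $y$, so $F(y)=\tilde y$. ∎

**Proof of Proposition 3.** Let $p\in K$ be interior to a minimizing segment with ends $y_\pm\in\Sigma$. The geodesics from $y_\pm$ minimize beyond $p$. So $y_\pm$ are regular at $p$, and their arrival directions are opposite, say $\pm\omega$.

Near $y_\pm$, the map $\Sigma\ni y\mapsto\omega_y(p)$ is a submersion to the unit sphere. Its image therefore contains $\mathcal O\cup(-\mathcal O)$ for some open neighbourhood $\mathcal O$ of $\omega$. Every open half-space meets this set in a nonempty open subset of the sphere, on which no nonzero cubic form vanishes identically.

So for each $p\in K$ and each normalized pair $(\nu,Q)$ there is a suitable source in $\Sigma$. The same source works for all nearby triples $(p,\nu,Q)$. By compactness, finitely many sources suffice. ∎

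**Proof of Corollary 4.** Let $\mathbf e_i$ be the unit vector in the direction $(-1)^i(1,i,\dots,i^{n-1})$, for $1\le i\le3n-1$. Any $n$ of these vectors are independent. Every open half-space contains at least $n$ of them, by Gale's lemma (see [M, Lemma 3.5.1] and its proof). Both properties survive small perturbations.

Let $\Sigma_i$ be the unit ball centred at $-R\mathbf e_i$. Rays have Euclidean curvature at most $|\nabla\log c|\le\varepsilon$. A minimizing ray from $\Sigma_i$ to $K$ has Euclidean length at most $e^{2\varepsilon}(R+2)$. Its final direction is therefore within $O(R^{-1}+\varepsilon R)$ of $\mathbf e_i$. Fix $R$ large and then $\varepsilon$ small. The sources then $1$-surround every point of $K$ outside the compact set
$$
Z=K\cap\bigcup_i\big(\operatorname{Cut}(y_i)\cap\operatorname{Cut}(y_i')\big).
$$

The distance to the cut locus is locally Lipschitz in the initial direction wherever it is finite [IT]. So every cut locus has $\sigma$-finite Hausdorff measure $\mathcal H^{n-1}$ and Lebesgue measure zero. By Fubini's theorem and the symmetry of the cut relation,
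$$
\int_{\Sigma_i}\mathcal H^{n-1}\big(\operatorname{Cut}(y_i)\cap\operatorname{Cut}(y')\big)\,dy'
=\int_{\operatorname{Cut}(y_i)}|\Sigma_i\cap\operatorname{Cut}(p)|\,d\mathcal H^{n-1}(p)=0 .
$$
Hence $\mathcal H^{n-1}(Z)=0$ for almost all choices of the $y_i'$. The complement of such a closed set is connected and dense. Apply Theorem 1(a) with $D=\mathbb R^n\setminus Z$, and use continuity. ∎

## References

[BeK] M. Belishev, Y. Kurylev, *To the reconstruction of a Riemannian manifold via its spectral data (BC-method)*, Comm. PDE 17 (1992).

[BuK] A. Bukhgeim, M. Klibanov, *Uniqueness in the large of a class of multidimensional inverse problems*, Soviet Math. Dokl. 24 (1981).

[Bu] L. Busch, *Analytic Fourier integral operators and a problem from seismic inversion*, arXiv:2505.08472.

[FG] R. Felea, A. Greenleaf, *Fourier integral operators with open umbrellas and seismic inversion for cusp caustics*, arXiv:1001.4848.

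[HLO] T. Helin, M. Lassas, L. Oksanen, *An inverse problem for the wave equation with one measurement and the pseudorandom source*, Anal. PDE 5 (2012).

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[ISTU] J. Ilmavirta, T. Saksala, A. Tarikere, G. Uhlmann, *Determination of wave speed from point sources*, arXiv:2609.06225.

[IT] J. Itoh, M. Tanaka, *The Lipschitz continuity of the distance function to the cut locus*, Trans. AMS 353 (2001).

[KLN] M. Klibanov, J. Li, T. Niu, *Two 3-dimensional coefficient inverse problems for wave-like equations with a single location of the point source*, arXiv:2611.33688.

[MPS] S. Ma, L. Potenciano-Machado, M. Salo, *Fixed angle inverse scattering for sound speeds close to constant*, arXiv:2109.07761.

[M] J. Matoušek, *Using the Borsuk–Ulam Theorem*, Springer, 2003.

[ORS1] L. Oksanen, Rakesh, M. Salo, *Rigidity in fixed angle inverse scattering for Riemannian metrics*, arXiv:2410.06864.

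[ORS2] L. Oksanen, Rakesh, M. Salo, *Fixed angle inverse scattering with non-constant velocity*, preprint, 2025.

[ORS3] L. Oksanen, Rakesh, M. Salo, *Semiglobal uniqueness for the Lorentzian Calderón problem*, arXiv:2608.13116.

[OSH] T. Op 't Root, C. Stolk, M. de Hoop, *Linearized inverse scattering based on seismic reverse time migration*, arXiv:1012.4278.

[RS] Rakesh, M. Salo, *The fixed angle scattering problem and wave equation inverse problems with two measurements*, arXiv:1901.05402.

[R] V. Romanov, *Investigation Methods for Inverse Problems*, VSP, 2002.

[SU] P. Stefanov, G. Uhlmann, *Recovery of a source term or a speed with one measurement and applications*, Trans. AMS 365 (2013).
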